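\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{New upper bounds for spectral gaps of sphere packings and for lattice transference}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Exponentials whose frequencies form a $1$-separated subset of $\R^n$ are shown to satisfy Ingham's inequality on every ball of radius $(1/\pi^2+o(1))n$. The classical radius is $(1/(2\pi)+o(1))n$. For lattices we go further: there is an absolute constant $c<1/\pi^2=0.1013\ldots$ such that $\lambda_1(\Lambda)\mu(\Lambda^*)\le cn$ and $\lambda_1(\Lambda)\lambda_n(\Lambda^*)\le cn$ in all large dimensions. This improves the constant $0.1275$ of Aggarwal and Stephens-Davidowitz in Banaszczyk's transference theorem. It follows that the packing density of a lattice times the covering density of its dual is exponentially small. The proof applies the maximum principle to theta functions and constructs no test function.
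\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Packings and their duals}
Let $\delta_n$ be the greatest density of a packing of $\R^n$ by equal balls. Kabatyanskii and Levenshtein~\cite{KL} proved that $\delta_n\le 2^{-(0.599+o(1))n}$. For decades afterwards only the subexponential factor moved, in work of Levenshtein~\cite{Lev}, Cohn and Zhao~\cite{CZ}, and Sardari and Zargar~\cite{SZ}. In 2026 the Cohn--Elkies linear programming bound was shown to equal $(e/2\pi+o(1))^{n/2}=2^{-(0.6044\ldots+o(1))n}$~\cite{OAI}. Salmon~\cite{Sal} then found the exact rate of Delsarte's bound for spherical codes, and Zubrilina~\cite{Zub} proved that $\delta_n$ is exponentially smaller than the Cohn--Elkies bound.

The central problem in this subject is the exponent of $\delta_n$, and the present paper does not improve it. We make progress on a companion question: how large a ball can the Fourier transform of a packing avoid? The question has two classical forms.

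The first concerns arbitrary packings. Call $X\subset\R^n$ \emph{$d$-separated} if its points are at mutual distance at least $d$, and write $e(x):=e^{2\pi ix}$. The multidimensional form of Ingham's theorem~\cite{BKL} says that, for $1$-separated $X$,
\begin{equation}\label{ingham}
\int_B\Big|\sum_{x\in X}c_x\,e(\langle x,\xi\rangle)\Big|^2d\xi\gg\sum_{x\in X}|c_x|^2
\end{equation}
on every ball $B$ of radius greater than $j_{n/2-1}/\pi\sim n/(2\pi)$. Here $j_\alpha$ is the first positive zero of the Bessel function $J_\alpha$.

The second concerns a lattice $\Lambda\subset\R^n$ and its dual $\Lambda^*$. Write $\lambda_1\le\dots\le\lambda_n$ for the successive minima and $\mu$ for the covering radius. Banaszczyk's transference theorem~\cite{Ban} gives
\begin{equation}\label{transfer}
\lambda_1(\Lambda)\,\mu(\Lambda^*)\le (c+o(1))\,n
\end{equation}
with $c=1/(2\pi)$. Aggarwal and Stephens-Davidowitz~\cite{AS} lowered this to $c=0.1275$ by counting short vectors with the bound of~\cite{KL}. That is the best earlier constant we know. By the Minkowski--Hlawka theorem and a comparison of volumes, \eqref{transfer} is false for $c<1/(2\pi e)$.

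\subsection{Main results and general strategy}
Our first theorem holds for every packing.

\begin{theorem}\label{main1}
Let $\varepsilon>0$, and let $n$ be sufficiently large in terms of $\varepsilon$. For every finite $1$-separated $X\subset\R^n$, all $c_x\in\mathbb C$, and every ball $B$ of radius $(1/\pi^2+\varepsilon)n$,
\[
\int_B\Big|\sum_{x\in X}c_x\,e(\langle x,\xi\rangle)\Big|^2d\xi\ \ge\ \frac14\Big(\frac{2n}{\pi^3}\Big)^{n/2}\sum_{x\in X}|c_x|^2 .
\]
\end{theorem}

For lattices, the constant $1/\pi^2$ can be passed.

\begin{theorem}\label{main2}
There is an absolute constant $c<1/\pi^2$ such that, for all sufficiently large $n$, every lattice $\Lambda\subset\R^n$ satisfies
\[
\lambda_1(\Lambda)\,\mu(\Lambda^*)\le cn\qquad\text{and}\qquad\lambda_1(\Lambda)\,\lambda_n(\Lambda^*)\le cn .
\]
\end{theorem}

The margin below $1/\pi^2$ is effective but tiny. Let $\delta(\Lambda)$ and $\vartheta(\Lambda)$ denote the packing and covering densities of $\Lambda$.

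\begin{corollary}\label{cor}
For all sufficiently large $n$, every lattice $\Lambda\subset\R^n$ satisfies $\delta(\Lambda)\,\vartheta(\Lambda^*)\le(e/\pi)^n$. Moreover, every ellipsoid whose interior misses $\Lambda$ has lattice width at most $2n/\pi^2$.
\end{corollary}

The earlier constants bound $\delta(\Lambda)\vartheta(\Lambda^*)$ only by an exponentially large quantity, as Table~\ref{tab} shows.

\begin{table}[h]
\begin{tabular}{l|c|c}
 & $c$ in \eqref{transfer} & bound for $(\delta(\Lambda)\vartheta(\Lambda^*))^{1/n}$\\ \hline
Banaszczyk & $0.1592$ & $1.360$\\
Aggarwal--Stephens-Davidowitz & $0.1275$ & $1.089$\\
Theorem~\ref{main2} & $0.1014$ & $0.866$\\ \hline
Limit of any possible improvement & $0.0585$ & $0.500$
\end{tabular}
\medskip
\caption{Asymptotic transference constants.}\label{tab}
\end{table}

The proofs in \cite{Ban,AS} apply Poisson summation to a single real Gaussian. We use a curve of complex Gaussians at once. Attached to the packing is a theta function $\Theta(z)$ with constant term $1$. The packing condition bounds $\Theta-1$ on one side of an explicit region of the right half-plane. Positivity of the Fourier transform bounds it on the other side, in terms of the unknown supremum $M$ of $\Theta$ on a real half-line.

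The maximum principle then shows that $\Theta-1$ is exponentially smaller than $M$ at real points inside the region. If the Fourier transform had a large gap, $M$ would be essentially attained at such a point, which forces $\Theta$ to be close to $1$ there. But the gap also forces $\Theta$ to be small near the end of the half-line, and this is a contradiction.

The region is the one used by Zubrilina~\cite[\S1.2]{Zub}, who builds on~\cite{OAI}; our functions $h$ and $\Psi$ are essentially her $z$ and $H$. She integrates along its boundary to construct an auxiliary function, whose sign she determines by the saddle point method. We also take from~\cite{Zub} a bound on pairs of points, and the idea of detecting cancellation through many-fold sums. What is new here is the self-improving use of the maximum principle, and a cancellation estimate for lattices that is uniform over all twists by characters.

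\subsection{Structure of the paper}
Section~\ref{geom} bounds Gaussian sums over pairs of points in a packing. Section~\ref{maxp} contains the maximum principle, and Section~\ref{canc} the cancellation estimate. The main theorems are proved in Section~\ref{comp}.

\section{Geometric input}\label{geom}

Put $\beta:=\sqrt{2e/\pi}$. The following is the only recent result that we use.

\begin{lemma}[{\cite[Lemma 6(i)]{Zub}}]\label{zub}
Fix a sufficiently large $L$ and $0\le b\le1-1/(2L^2)$. Let $X,Y\subset\R^n$ be finite $1$-separated sets, all of whose points have norm $L+o(1)$. The number of pairs $(x,y)\in X\times Y$ with $\langle x,y\rangle\ge b|x||y|$ is at most
\[
\sqrt{|X||Y|}\,\big(\beta L\sqrt{1-b^2}\big)^n\exp\big(O(nL^2e^{-8L^2})+o(n)\big).
\]
\end{lemma}

The next lemma is a two-set version of \cite[Lemma 7]{Zub}, proved by the same averaging.

\begin{lemma}\label{pairs}
Fix $r>1$. Uniformly over finite $1$-separated sets $X,Y\subset\R^n$,
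\[
\#\{(x,y)\in X\times Y:\ 1\le|x-y|\le r\}\le\sqrt{|X||Y|}\,(\beta r)^ne^{o(n)} .
\]
\end{lemma}

\begin{proof}
Fix $r'>r$ and a large $L$. Let $b:=1-r'^2/(2L^2)$ and $S:=\{w:L-1/n\le|w|\le L\}$. For large $n$, two points of $S$ at distance at most $r$ make an angle whose cosine is at least $b$. Apply Lemma~\ref{zub} to $(X-w)\cap S$ and $(Y-w)\cap S$, and integrate over $w\in\R^n$. By Cauchy--Schwarz, the square root integrates to at most $\vol(S)\sqrt{|X||Y|}$.

A pair with difference $v$ is counted with weight $\vol(S\cap(S+v))$. For $1\le|v|\le r$, consider the slices of $S\cap(S+v)$ orthogonal to $v$ and within a small multiple of $1/n$ of its centre. Each contains an annulus of width $\gg1/n$ and radius $\sqrt{L^2-|v|^2/4}+O(1/n)$. The weight is therefore at least $\vol(S)(1-r^2/(4L^2))^{n/2}e^{-o(n)}$.

Since $L^2(1-b^2)=r'^2(1-r'^2/(4L^2))$, the number of pairs is at most
\[
\sqrt{|X||Y|}\,(\beta r')^n\exp\big(O(nL^2e^{-8L^2})+o(n)\big).
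\]
Let $L\to\infty$ and $r'\to r$.
\end{proof}

For the rest of the paper, set $\nu:=n/2$ and $d_n:=\sqrt n/\pi$.

\begin{proposition}\label{gauss}
There are numbers $1\le K_n=e^{o(n)}$ such that, for every finite $d_n$-separated $X\subset\R^n$, all $c_x$ with $\sum|c_x|^2=1$, and all $y>0$,
\[
A(y):=\sum_{x\ne x'}|c_xc_{x'}|\,e^{-\pi y|x-x'|^2}\le K_n\min(y,\pi/2)^{-\nu}.
\]
\end{proposition}

\begin{proof}
Let $Q(r)$ be the sum of $|c_xc_{x'}|$ over pairs with $0<|x-x'|\le rd_n$. It vanishes for $r<1$. For $r\ge1$, a volume comparison shows that each point has at most $(3r)^n$ such neighbours, so $Q(r)\le(3r)^n$.

Fix $r>1$. Put $X_j:=\{x:2^j\le|c_x|<2^{j+1}\}$ and $J:=\lceil n\log_2(3r)\rceil+1$. Pairs from $X_i\times X_j$ with $|i-j|>J$ contribute at most $2\cdot2^{-J}(3r)^n\le1$ to $Q(r)$. By Lemma~\ref{pairs}, the other pairs contribute at most
\[
(\beta r)^ne^{o(n)}\sum_{|i-j|\le J}2^{i+j+2}\sqrt{|X_i||X_j|}\le4(2J+1)(\beta r)^ne^{o(n)} .
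\]
Thus $Q(r)\le(\beta r)^ne^{o(n)}$. As $Q$ is monotone, this holds uniformly for bounded $r\ge1$. Now
\[
A(y)=\int_1^\infty Q(r)\,\frac{2nyr}{\pi}\,e^{-nyr^2/\pi}\,dr,\qquad\max_{r>0}\ \beta r\,e^{-yr^2/\pi}=y^{-1/2}.
\]
Using $Q(r)\le(3r)^n$ for large $r$, we get $A(y)\le e^{o(n)}y^{-\nu}$ uniformly for $1\le y\le\pi/2$.

The range $y\ge\pi/2$ follows because $A$ is decreasing. The range $y\le1$ follows because
\[
y^\nu(1+A(y))=\int_{\R^n}\Big|\sum_x|c_x|\,e(\langle x,\xi\rangle)\Big|^2e^{-\pi|\xi|^2/y}\,d\xi
\]
is increasing in $y$.
\end{proof}

Let $\Lambda$ be a lattice with $\lambda_1(\Lambda)\ge d_n$, and put $\theta(y):=\sum_{v\in\Lambda}e^{-\pi y|v|^2}$. Taking constant weights on the points of $\Lambda$ in larger and larger balls gives
\begin{equation}\label{theta}
\theta(y)-1\le K_n\min(y,\pi/2)^{-\nu},\qquad\text{and so}\qquad\theta(y)\le2K_n\min(y,1)^{-\nu}.
\end{equation}

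\section{A maximum principle}\label{maxp}

\subsection{The region}
On the strip $0\le\Re s\le1$, define
\[
h(s):=\frac{s}{1-s}\cot\frac{\pi s}{2},\qquad\Psi(s):=-\int_0^s\zeta\,\frac{h'(\zeta)}{h(\zeta)}\,d\zeta .
\]
The singularities of $h$ at $0$ and $1$ are removable. The function $h$ has no zeros in the strip, and $h(1-s)=1/h(s)$. For real $t$, put $a(t):=\tanh(\pi t/2)/t\in(0,\pi/2]$.

\begin{lemma}\label{region}
The following hold.
\begin{enumerate}
\item $h(1+it)=(1+it)a(t)$.
\item Uniformly in the strip, with $t=\operatorname{Im}s$, we have $|h|\asymp1$, $\Re h\asymp(1+|t|)^{-1}$ and $\Psi=O(\log(2+|t|))$.
\item On $[0,1]$, $h$ increases from $2/\pi$ to $\pi/2$, and $\Psi$ decreases strictly from $0$ to $-\log(\pi/2)$.
\item $\Re\Psi(1+it)=-\log a(t)$ and $\Re\Psi(it)=\frac12\log(1+t^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by substitution. It shows that $\arg h=\arctan t$ on both edges of the strip. As $t\to\pm\infty$, we have $h=\pm i+1/|t|+O(t^{-2})$ uniformly. Hence $\arg h$ is a bounded harmonic function, and $|\arg h|<\pi/2$ throughout. This gives the estimates for $h$ in (2). Next,
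\[
\frac{h'(s)}{h(s)}=\frac1{s(1-s)}-\frac{\pi}{\sin\pi s}.
\]
This is $O(t^{-2})$ for large $|t|$, which gives the estimate for $\Psi$. It is positive on $(0,1)$, since $\sin\pi s>\pi s(1-s)$. It is also invariant under $s\mapsto1-s$, so $\Psi(1)=-\frac12\log(h(1)/h(0))=-\log(\pi/2)$. This proves (3).

For (4), use (1) and $h(it)=1/h(1-it)$ to compute
\begin{align*}
\frac d{dt}\Re\Psi(1+it)&=-\Re\Big[(1+it)\Big(\frac{i}{1+it}+\frac{a'}a\Big)\Big]=-\frac{a'}{a},\\
\frac d{dt}\Re\Psi(it)&=-\Re\Big[it\Big(\frac{i}{1-it}-\frac{a'}a\Big)\Big]=\frac t{1+t^2}.
\end{align*}
The values at $t=0$ are given by (3).
\end{proof}

\subsection{Excluding a gap}
In this subsection $\nu$ is any large real number. The function $\gamma$ below records extra cancellation on the boundary. For Theorem~\ref{main1} we shall take $\gamma=0$ and $\delta=0$.

\begin{proposition}\label{key}
Fix a continuous, compactly supported $\gamma:\R\to[0,\infty)$ and a number $\delta$ with
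\begin{equation}\label{delta}
0\le\delta\le\int_\R\frac{\gamma(t)\,dt}{1+\cosh\pi t},\qquad\delta<|\Psi(1/2)| .
\end{equation}
Put $z(s):=e^{-\delta}h(s)$ and $W:=1/z(0)=e^\delta\pi/2$. Fix $U>1/W$ and a function $K=K(\nu)=e^{o(\nu)}$. Then the following holds for all sufficiently large $\nu$.

Let $m$ be a positive measure on $[0,\infty)$ such that $L(w):=\int e^{-\nu wu}\,dm(u)$ converges for $\Re w>0$, and put $\Theta(z):=z^{-\nu}L(1/z)$. Suppose that
\begin{enumerate}
\item[(a)] $|\Theta(y)-1|\le K\min(y,\pi/2)^{-\nu}$ for all real $y>0$;
\item[(b)] $|\Theta(z)-1|\le K(\Re z)^{-\nu}e^{-\nu\gamma(t)}$ for $z=z(1+it)$ and all real $t$.
\end{enumerate}
Then $m([0,U])\ge\frac14W^{-\nu}$.
\end{proposition}

\begin{proof}
Let $M:=\sup_{y\ge1/W}\Theta(y)$, which is finite by (a), and let $M':=K+M+1$. For real $w>0$ we have $L(w)\le M\min(w,W)^{-\nu}$. Since $m$ is positive,
\begin{equation}\label{dual}
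|\Theta(z)|\le M|z|^{-\nu}\min(\Re(1/z),W)^{-\nu}\qquad(\Re z>0).
\end{equation}

We first bound $\Theta-1$ on the two edges of the strip. For $z=z(it)$ we have $1/z=e^\delta(1-it)a(t)$. Thus $\Re(1/z)\le W$ and $|z|\Re(1/z)=(1+t^2)^{-1/2}$. By \eqref{dual}, hypothesis (b) and Lemma~\ref{region}(4),
\[
|\Theta(z(it))-1|\le M'e^{\nu\Re\Psi(it)},\qquad|\Theta(z(1+it))-1|\le M'e^{\nu(\Re\Psi(1+it)+\delta-\gamma(t))}.
\]
Let $P$ be the bounded harmonic function on the strip with $P(it)=0$ and $P(1+it)=\gamma(t)$. Put
\[
\chi(s):=\Re\Psi(s)+\delta\Re s-P(s).
\]
The function $\log|\Theta(z(s))-1|-\nu\chi(s)$ is subharmonic and is at most $\log M'$ on both edges. By \eqref{dual} and Lemma~\ref{region}(2), it is bounded above by $O(\log(2+|t|))$ inside. The Phragm\'en--Lindel\"of principle gives
\begin{equation}\label{PL}
|\Theta(z(s))-1|\le M'e^{\nu\chi(s)}\qquad(0\le s\le1).
\end{equation}

We claim that $\chi<0$ on $(0,1]$. For $0<s\le1/2$, the Poisson formula for the strip and \eqref{delta} give
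\[
P(s)=\int_\R\frac{\gamma(t)\sin\pi s}{2(\cosh\pi t+\cos\pi s)}\,dt\ \ge\ s\int_\R\frac{\gamma(t)\,dt}{1+\cosh\pi t}\ \ge\ \delta s,
\]
so $\chi(s)\le\Psi(s)<0$. For $1/2\le s\le1$ we have $\chi(s)\le\Psi(1/2)+\delta<0$. This proves the claim.

Note also that $z(1)>1$, since $\delta<|\Psi(1)|=\log(\pi/2)$. Use \eqref{PL} for $y\le z(1)$ and (a) for $y\ge z(1)$. We find that for each fixed $y_0>1/W$ there is $\kappa>0$, independent of $\nu$ and $m$, with
\begin{equation}\label{inside}
|\Theta(y)-1|\le M'e^{-\kappa\nu}\qquad(y\ge y_0).
\end{equation}

Now suppose that $m([0,U])<\frac14W^{-\nu}$. Fix $1/U<w_1<w_2<W$, and use \eqref{inside} with $y_0=1/w_2$. For $w_1\le w\le W$, split the integral defining $L(w)$ at $U$, and use $\log(w/w_1)\le(w-w_1)/w_1$. This gives
\begin{equation}\label{gap}
\Theta(1/w)=w^\nu L(w)\le\frac14+e^{-\nu(U-1/w_1)(w-w_1)}\,\Theta(1/w_1).
\end{equation}
Together, \eqref{inside} and \eqref{gap} cover all $y\ge1/W$, and they show that
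\[
M\le\frac54+(K+M+1)e^{-\kappa\nu}.
\]
For large $\nu$ it follows that $M\le2$, so $M'=e^{o(\nu)}$. Then \eqref{inside} gives $\Theta(1/w_2)=1+o(1)$, whereas \eqref{gap} gives $\Theta(1/w_2)\le\frac14+o(1)$. This is a contradiction.
\end{proof}

\section{Cancellation in theta functions}\label{canc}

Let $\Lambda\subset\R^n$ be a lattice with $\lambda_1(\Lambda)\ge d_n$, and again let $\nu=n/2$. For $\eta\in\R^n$, Poisson summation gives
\begin{equation}\label{poisson}
\Theta_\eta(z):=\sum_{v\in\Lambda}e(\langle v,\eta\rangle)\,e^{-\pi z|v|^2}=\frac{z^{-\nu}}{\covol\Lambda}\sum_{\xi\in\Lambda^*}e^{-\pi|\xi-\eta|^2/z}.
\end{equation}
The same formula with $\Lambda$ and $\Lambda^*$ exchanged shows that a real Gaussian has no more mass on a coset of $\Lambda$ than on $\Lambda$ itself~\cite{Ban}. The proof below begins with the classical duplication formula for theta functions, which is also the starting point of~\cite{RS}.

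\begin{proposition}\label{chirp}
Let $0<y\le1/2$ and $\tau^2\ge y$, and let $\ell\ge1$ be an integer. For every $\eta\in\R^n$,
\[
|\Theta_\eta(y+i\tau)|\le2K_n\,y^{-\nu}\big(\tau^2+y^2/\ell\big)^{\nu/(2\ell)} .
\]
\end{proposition}

\begin{proof}
Put $z:=y+i\tau$, $G(v):=e^{-\pi y|v|^2}$ and $F(\xi):=\Theta_\xi(y)$. By \eqref{poisson}, $F\ge0$. The map $(v,v')\mapsto(v+v',v-v')$ is a bijection from $\Lambda^2$ onto the set of pairs congruent modulo $2\Lambda$. Hence
\[
\Theta_\eta(z)^2=\sum_{C\in\Lambda/2\Lambda}g_C(\eta)g_C(0),\qquad g_C(\eta):=\sum_{p\in C}e(\langle p,\eta\rangle)\,e^{-\pi z|p|^2/2}.
\]
The same bijection gives
\[
\sum_C|g_C(\eta)|^2=\sum_{v,v'\in\Lambda}G(v)G(v')\,e\big(2\langle v',\eta\rangle-\tau\langle v,v'\rangle\big)\le\sum_{v'\in\Lambda}G(v')F(\tau v')=:T .
\]
By Cauchy--Schwarz, $|\Theta_\eta(z)|^2\le T$.

Let $G_\ell$ be the $\ell$-fold convolution of $G$ on $\Lambda$. H\"older's inequality gives
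\begin{equation}\label{holder}
T^\ell\le\theta(y)^{\ell-1}\sum_{v\in\Lambda}G(v)F(\tau v)^\ell=\theta(y)^{\ell-1}\sum_{w\in\Lambda}G_\ell(w)F(\tau w).
\end{equation}
We have
\[
|v|^2+\frac{|w-v|^2}{j}=\frac{j+1}{j}\Big|v-\frac{w}{j+1}\Big|^2+\frac{|w|^2}{j+1}.
\]
Induction, the coset inequality, and \eqref{theta} with $2y\le1$ therefore yield
\[
G_\ell(w)\le e^{-\pi y|w|^2/\ell}\prod_{j=1}^{\ell-1}\theta\Big(\frac{j+1}{j}\,y\Big)\le(2K_ny^{-\nu})^{\ell-1}\ell^{-\nu}e^{-\pi y|w|^2/\ell}.
\]

Put $q:=y/\ell+\tau^2/y\ge1$. Completing the square gives
\[
\frac{y|w|^2}{\ell}+\frac{|\xi-\tau w|^2}{y}=q\Big|w-\frac{\tau\xi}{yq}\Big|^2+\frac{|\xi|^2}{\ell q}.
\]
Expand $F$ by \eqref{poisson}. Sum over $w$ using the coset inequality, and then over $\xi$ using \eqref{poisson} again. We obtain
\[
\sum_{w\in\Lambda}e^{-\pi y|w|^2/\ell}F(\tau w)\le y^{-\nu}\theta(q)\,(\ell q)^\nu\theta(\ell q)\le(2K_n)^2(\ell q/y)^\nu .
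\]
Since $F\ge0$, we may insert these bounds in \eqref{holder}. The result is $T^\ell\le(2K_n)^{2\ell}y^{-2\nu\ell}(yq)^\nu$, and $yq=\tau^2+y^2/\ell$.
\end{proof}

\section{Comparison with previous bounds}\label{comp}

\subsection{Improving Ingham's inequality}
\begin{proof}[Proof of Theorem~\ref{main1}]
Multiplying the $c_x$ by a character, we may centre $B$ at the origin. Dilate $X$ by $d_n$, normalize so that $\sum|c_x|^2=1$, and put $f(\xi):=\sum_xc_xe(\langle x,\xi\rangle)$ for the dilated set. Then
\[
\Theta(z):=\sum_{x,x'}c_x\overline{c_{x'}}\,e^{-\pi z|x-x'|^2}=z^{-\nu}\int_{\R^n}|f(\xi)|^2e^{-\pi|\xi|^2/z}\,d\xi .
\]
This has the form required in Proposition~\ref{key}, with $m$ the image of $|f|^2d\xi$ under $u=\pi|\xi|^2/\nu$. Proposition~\ref{gauss} gives (a) and (b) with $\gamma=0$ and $\delta=0$.

Take $U:=\frac2\pi(1+\pi^2\varepsilon)^2$. We find that $|f|^2$ has integral at least $\frac14(2/\pi)^{n/2}$ over the ball of radius $(1+\pi^2\varepsilon)d_n$. Undoing the dilation multiplies the radius by $d_n$ and the integral by $d_n^n$. Since $d_n^2=n/\pi^2$, this is the theorem.
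\end{proof}

\subsection{Improving the transference theorem}
\begin{proof}[Proof of Theorem~\ref{main2}]
Scale $\Lambda$ so that $\lambda_1(\Lambda)=d_n$. We first choose the parameters. Fix $\ell$ so large that $\rho:=\tanh^2(2\pi)+1/(9\ell)<1$, and put $\gamma_0:=\frac1{2\ell}\log(1/\rho)$, which lies in $(0,\log3)$. Fix a nonzero continuous function $\gamma$, supported in $[3,4]$, with $0\le\gamma\le\gamma_0/2$. Then fix $0<\delta\le1/10$ satisfying \eqref{delta}, and fix $U$ with $\frac2\pi e^{-\delta}<U<\frac2\pi$.

For $3\le t\le4$, the point $z(1+it)=y+i\tau$ has $1/5\le y\le1/3$ and $0.9\le\tau\le\tanh(2\pi)$. At these points, Proposition~\ref{chirp} and the inequality $1\le y^{-\nu}e^{-\nu\gamma_0}$ give
\begin{equation}\label{saving}
\sup_\eta|\Theta_\eta(z)|+1\le3K_n\,y^{-\nu}e^{-\nu\gamma_0}.
\end{equation}

\emph{The covering radius.} Fix $\eta\in\R^n$. By \eqref{poisson}, $\Theta_\eta$ has the form required in Proposition~\ref{key}, with $m$ supported on the numbers $\pi|\xi-\eta|^2/\nu$ for $\xi\in\Lambda^*$. Hypothesis (a) follows from \eqref{theta}. So does (b) for $t\notin[3,4]$, and for $t\in[3,4]$ it follows from \eqref{saving}. Hence, for large $n$, some $\xi\in\Lambda^*$ has $|\xi-\eta|^2\le nU/(2\pi)$. The threshold for $n$ does not depend on $\Lambda$ or $\eta$. Therefore
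\[
\lambda_1(\Lambda)\,\mu(\Lambda^*)\le\sqrt{\frac{\pi U}{2}}\cdot\frac{n}{\pi^2}.
\]

\emph{The last minimum.} Fix a unit vector $\omega$. Poisson summation gives
\[
\Theta(z):=\sum_{v\in\Lambda}\big(1-2\pi z\langle v,\omega\rangle^2\big)e^{-\pi z|v|^2}=\frac{2\pi z^{-\nu-1}}{\covol\Lambda}\sum_{\xi\in\Lambda^*}\langle\xi,\omega\rangle^2e^{-\pi|\xi|^2/z}.
\]
We apply Proposition~\ref{key} with $\nu+1$ in place of $\nu$. Using $x\le ne^{x/n}$ and \eqref{theta}, we have for $y=\Re z$
\[
|\Theta(z)-1|\le\Big(1+\frac{2n|z|}{y}\Big)\big(\theta((1-1/n)y)-1\big)\ll nK_n\frac{|z|}{y}\min(y,\pi/2)^{-\nu}.
\]
This gives (a). Since $|z(1+it)|$ is bounded, it also gives (b) for $t\notin[3,4]$.

For $t\in[3,4]$, consider $g(r):=\Theta_{r\omega}(z)$ as a function of $r\in\R$. Then
\[
\Theta(z)=g(0)+\frac z{2\pi}\,g''(0).
\]
The norm $\|g\|_\infty$ is bounded by \eqref{saving}. Termwise differentiation and \eqref{theta} give $\|g^{(4)}\|_\infty\ll n^2K_ny^{-\nu}$. The Landau--Kolmogorov inequality $\|g''\|_\infty^2\ll\|g\|_\infty\|g^{(4)}\|_\infty$ now yields
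\[
|\Theta(z)-1|\ll nK_n\,y^{-\nu}e^{-\nu\gamma_0/2},
\]
which is (b).

We conclude that for every $\omega$ some $\xi\in\Lambda^*$ satisfies $\langle\xi,\omega\rangle\ne0$ and $|\xi|^2\le(n+2)U/(2\pi)$. Such vectors therefore span $\R^n$, and
\[
\lambda_1(\Lambda)\,\lambda_n(\Lambda^*)\le\sqrt{\frac{\pi U}{2}}\cdot\frac{\sqrt{n(n+2)}}{\pi^2}.
\]
As $\pi U/2<1$, both assertions hold for large $n$ with any $c$ such that $\sqrt{\pi U/2}<\pi^2c<1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The volume $v_n$ of the unit ball satisfies $v_n\le(2\pi e/n)^{n/2}$. Hence
\[
\delta(\Lambda)\,\vartheta(\Lambda^*)=v_n^2\big(\lambda_1(\Lambda)\mu(\Lambda^*)/2\big)^n\le(\pi ec)^n\le(e/\pi)^n .
\]
For the second assertion, apply a linear map so that the ellipsoid is a ball. Its radius is at most $\mu(\Lambda)$, so its lattice width is at most $2\mu(\Lambda)\lambda_1(\Lambda^*)\le2n/\pi^2$.
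\end{proof}

\begin{remark}
Nearly all of the gain over \cite{AS} comes from Proposition~\ref{key}, and very little from the recent Lemma~\ref{zub}. The consequence of \cite{KL} used in \cite{AS} is that a lattice has at most $(2^{0.401}r)^ne^{o(n)}$ vectors of length at most $r\lambda_1$, for $r\ge1$. This already gives \eqref{theta} when $\lambda_1(\Lambda)\ge2^{0.401}d_n/\beta$. With that input alone, our proof yields both inequalities of Theorem~\ref{main2} with $c=0.1018$.
\end{remark}

\end{document}
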